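\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bits}{\{\pm1\}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\ip}[2]{\langle #1,\,#2\rangle}
\DeclareMathOperator*{\E}{\mathbf{E}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\corr}{corr}
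\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\re}{Re}

\title{Agnostic Learning of Polynomial Threshold Functions\\ in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that polynomial threshold functions (PTFs) of any constant degree are agnostically learnable with membership queries in fully polynomial time, under every product distribution.
For an arbitrary Boolean target on $n$ variables, our algorithm finds a hypothesis whose error is within $\eps$ of that of the best degree-$d$ PTF, in time $(n/\eps)^{2^{O(d)}}$.
Its queries are nonadaptive, and it needs only unlabeled samples from the distribution.
For $d\ge2$, the best previous bound under the uniform Boolean or Gaussian distribution was $n^{\poly(1/\eps)}$, even with queries.

The same algorithm learns majorities and intersections of polynomially many constant-degree PTFs in polynomial time.
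It also agnostically learns polynomials of any constant degree over $\mathbb{F}_2$ in time $\poly(n,1/\eps)$.
All three results come from a weak learner for polynomial phases $e^{\mathrm{i}p(x)}$.
We construct it by induction on the degree, using no anti-concentration bounds and no inverse theorems.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:introduction}

A polynomial threshold function (PTF) of degree $d$ is a classifier of the form $\sign(p(x))$, where $p$ is a real polynomial of degree at most $d$.
PTFs of degree one are halfspaces.
Degree two gives balls, ellipsoids, and the optimal rules for distinguishing two Gaussians, and higher degrees give the classifiers produced by polynomial kernels.
When the labels are noiseless, PTFs of constant degree are no harder to learn than halfspaces: one lists all monomials and solves a linear program~\cite{BEHW89}.

In the \emph{agnostic} model~\cite{KSS94}, nothing is assumed about the labels, and the learner must nearly match the best function in the class.
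This is believed to be intractable for arbitrary input distributions, even for halfspaces~\cite{Dan16}, so most work concerns the uniform distribution on $\bits^n$, the Gaussian distribution, or other product distributions.
Here the reduction from PTFs to halfspaces breaks down, because the monomials of a product distribution are far from independent.

We study the following problem.
Let $\mu=\mu_1\times\cdots\times\mu_n$ be a product of Borel probability measures on $\R$.
For a measurable target $f:\R^n\to\bits$ and a hypothesis $s:\R^n\to\bits$, write
\[
  \err_f(s):=\Pr_{z\sim\mu}[f(z)\ne s(z)]\,,
  \qquad
  \OPT_{f,d}:=\inf\{\err_f(h): h\text{ is a degree-$d$ PTF}\}\,.
\]
The learner must output an efficiently computable $s$ with $\err_f(s)\le\OPT_{f,d}+\eps$.
Once it is output, the hypothesis has no further access to $f$.

The standard tool is the polynomial regression algorithm of Kalai, Klivans, Mansour, and Servedio~\cite{KKMS08}.
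A long line of work on the sensitivity of PTFs~\cite{DHK10,Kan11,Kan14,Ope26} shows that it runs in time $n^{\poly(d/\eps)}$ under the uniform and Gaussian distributions.
With random examples alone, there is strong evidence that the exponent of $n$ must grow with $1/\eps$~\cite{KKMS08,DKR23}.

\subsection{Our Results}
\label{subsec:our-results}

Feldman~\cite{Fel09} and Gopalan, Kalai, and Klivans~\cite{GKK08} asked whether \emph{membership queries} make agnostic learning of natural classes such as halfspaces efficient.
Queries are now known to help for halfspaces.
Diakonikolas, Kane, Kontonis, Tzamos, and Zarifis~\cite{DKKTZ24} obtained running time $\poly(n)+2^{\poly(1/\eps)}$ in Gaussian space, and De, Mossel, Nadimpalli, and Neeman~\cite{DMNN26} recently did the same on the hypercube.
Both algorithms find a few relevant directions and then search over them exhaustively.
The search is exponential in $1/\eps$.
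Moreover, a PTF of degree two need not have few relevant directions, as the example of a ball shows.

We take a different approach, which works in every degree and is polynomial in $1/\eps$.
Throughout, the learner does not know $\mu$, but it may draw unlabeled samples from $\mu$ and query $f$.

\begin{theorem}[Agnostic learner for PTFs]
\label{thm:main}
Let $\mu$ be any product distribution on $\R^n$, let $d\ge1$, and let $\eps\in(0,1/2)$.
There is an algorithm that makes nonadaptive queries to an arbitrary $f:\R^n\to\bits$ and, with probability at least $2/3$, outputs a hypothesis $s$ satisfying
\[
  \err_f(s)\le\OPT_{f,d}+\eps\,.
\]
Its running time, and the time needed to evaluate $s$, are at most $(n/\eps)^{2^{O(d)}}$.
\end{theorem}

The case $d=1$ has the running time asked for in~\cite{GKK08}.
Our focus is on $d\ge2$.
There, to our knowledge, no algorithm was known whose exponent of $n$ is independent of $\eps$, even allowing an arbitrary additional factor depending on $\eps$.

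Each coordinate of each query is copied from the same coordinate of a sample.
In particular, under the uniform distribution on $\bits^n$ all queries lie in the cube.
Real inputs are only compared and copied, and all other computation is on numbers of bounded precision; see Remark~\ref{rem:precision}.
We have not tried to optimize the exponent.

Unlike the learner of~\cite{DMNN26}, ours is improper.
This appears to be necessary: a proper learner with this running time for Gaussian halfspaces would refute the small-set expansion hypothesis~\cite{DKKTZ24}.
Under standard hardness assumptions, one also cannot remove the queries~\cite{DKR23} or allow arbitrary input distributions~\cite{Fel09,Dan16}.

Since $\eps$ may be polynomially small, the method also learns circuits with a full layer of PTF gates.

\begin{theorem}[Majorities of PTFs]
\label{thm:majority}
Let $\mu$ be any product distribution on $\R^n$, let $d,k\ge1$, and let $\eps\in(0,1/2)$.
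There is an algorithm that makes nonadaptive queries to $f:\R^n\to\bits$, runs in time $(nk/\eps)^{2^{O(d)}}$, and has the following guarantee.
If $h=\sign(h_1+\cdots+h_k)$ for degree-$d$ PTFs $h_1,\ldots,h_k$, then with probability at least $2/3$ its output $s$ satisfies
\[
  \err_f(s)\le(2k+1)\,\err_f(h)+\eps\,.
\]
In particular, $\err_f(s)\le\eps$ when $f$ is itself such a majority.
\end{theorem}

An intersection of $k$ PTFs is a majority of $2k$ PTFs, half of them constant.
Thus a set defined by $k$ polynomial inequalities of constant degree is learnable with queries in time $\poly(n,k,1/\eps)$.
By contrast, statistical query algorithms have complexity $n^{\Omega(k)}$ for intersections of $k$ quadratic PTFs under the Gaussian distribution~\cite{DKMRT26}.

Finally, the threshold may be replaced by a modular test.

\begin{theorem}[Agnostic learner for modular polynomials]
\label{thm:modular}
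Let $\mu$ be any product distribution on $\{0,1\}^n$, let $d\ge1$, $\ell\ge2$, and $\eps\in(0,1/2)$.
Let $\mathcal C$ be the class of functions $\theta(P(z)\bmod\ell)$, where $P$ is an integer polynomial of degree at most $d$ and $\theta:\Z_\ell\to\bits$ is arbitrary.
There is an algorithm that makes nonadaptive queries to an arbitrary $f:\{0,1\}^n\to\bits$, runs in time $(n\ell/\eps)^{2^{O(d)}}$, and with probability at least $2/3$ outputs $s$ satisfying
\[
  \err_f(s)\le\min_{h\in\mathcal C}\err_f(h)+\eps\,.
\]
\end{theorem}

For $\ell=2$, the class $\mathcal C$ is the Reed--Muller code of order $d$.
In this case, order one is the setting of the Goldreich--Levin algorithm~\cite{GL89}, and order two was recently obtained by Arunachalam, Dutt, Grewal, and Gupte~\cite{ADGG26} from an algorithmic polynomial Freiman--Ruzsa theorem.

\subsection{Overview of Theorem~\ref{thm:main}}
\label{subsec:overview}

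We describe the argument for the uniform distribution on the cube.
A \emph{phase of degree $d$} is a function $\chi=e^{\mathrm{i}p}$, where $p$ is a real polynomial of degree at most $d$.
Every degree-$d$ PTF is a linear combination of such phases whose coefficients have total magnitude $n^{O(d)}$ (Lemma~\ref{lem:ptf-norm}).
By boosting, it is therefore enough to construct a \emph{weak learner}: if $f$ has correlation $\gamma$ with some phase of degree $d$, it should output a function having correlation about $\gamma^2$ with $f$.
The output need not be a phase.

Split the input as $(x,y)$, where $x$ consists of the first $i$ coordinates, and view a function as a matrix with rows $x$ and columns $y$.
The one structural fact that we use is that the ratio of two rows of a phase,
\[
  y\longmapsto\chi(x,y)\,\overline{\chi(q,y)}\,,
\]
is a phase of degree $d-1$.
A learner for degree $d-1$ can therefore predict the whole of row $x$ from a few of its entries, provided that it may consult some \emph{reference rows} $q$.

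This does not yet give a hypothesis, since both the entries of row $x$ and the reference rows are still unknown functions.
Learning them recursively would lose a polynomial factor at each level of a recursion whose depth grows with $n$.
We avoid this loss in three steps.

\paragraph{Step 1: Sweeping over the Coordinates.}
We construct $g_0=f,g_1,\ldots,g_n$ by moving the split one coordinate at a time.
Each row of $g_i$ is computed from a few entries of the same row of $g_{i-1}$, together with a few random reference rows.
The reference rows are always taken from the \emph{original} function $f$.
Taking them from $g_{i-1}$ would again lead to a branching recursion.

The price is that $g_i$ need not imitate $g_{i-1}$ well, and so we compare it directly with $f$.
For a phase $\chi$, we track the quantity
\[
  \Delta_i:=\E_y\Bigl|\E_x\bigl[(f-g_i)(x,y)\,\overline{\chi(x,y)}\bigr]\Bigr|^2\,.
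\]
Moving the split can only decrease this quantity, by Jensen's inequality.
We show that the reference rows of $f$ provide the tests needed to keep it from growing when $g_{i-1}$ is replaced by $g_i$.
The errors of the $n$ stages then add.
Since $\Delta_0=0$, we find that $\Delta_n=|\ip{f-g_n}{\chi}|^2$ is small.

\paragraph{Step 2: Evaluating in One Pass.}
Our induction hypothesis is that the learner for degree $d-1$ is \emph{nonadaptive}.
With a common random seed, it inspects the same columns in every row.
To compute $g_n(z)$, we read $z$ from left to right and maintain a table of values of $g_i$ on the current prefix of $z$, the prefixes of the reference rows, and a fixed set of columns.
Each table has polynomial size and is computed from the previous one.
The values of $f$ that this requires lie at points that do not depend on $z$, so they can be queried in advance.
The new algorithm is thus nonadaptive too, which lets the induction continue.

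\paragraph{Step 3: From Imitation to Correlation.}
The function $g_n$ has about the same correlation with $\chi$ as $f$ does, but it could still be orthogonal to $f$.
We add a small penalty term to each stage, so that the sweep essentially does not increase the $L^2$ norm.
If $\re\ip{f}{g_n}$ is noticeably smaller than $\|g_n\|^2$, then moving $g_n$ slightly toward $f$ decreases its norm and preserves its correlation with $\chi$.
We make this move and sweep again.
The norm cannot keep decreasing, so we reach a function $g$ with $\re\ip{f}{g}\gtrsim\|g\|^2\gtrsim|\ip{f}{\chi}|^2$.

\paragraph{Putting Everything Together.}
These steps turn a nonadaptive weak learner for degree $d-1$ into one for degree $d$ with polynomial overhead.
In degree zero, a single random query suffices.
After $d$ steps the exponent is $2^{O(d)}$.
The argument works for any product distribution over a finite alphabet, and we handle distributions on $\R^n$ by cutting each coordinate into intervals.

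\subsection{Related Work}
\label{subsec:related-work}

\paragraph{Agnostic Learning of PTFs.}
The sharpest analysis of polynomial regression under the Gaussian distribution gives time $n^{\widetilde O(d^2/\eps^2)}$~\cite{Kan11,PSW26}.
Polynomial time is possible with weaker guarantees of the form $\OPT^{c}+\eps$; see, for example,~\cite{DKS18}.
With queries, the algorithm of~\cite{DKKTZ24} applies to functions that depend on a low-dimensional subspace.
For general PTFs on the cube, Karchmer~\cite{Kar23} used multiparty communication complexity to obtain an agnostic query learner with running time roughly $2^{n-n/(d+1)}$, which also handles circuits with a sublinear number of PTF gates.

\paragraph{Intersections and Majorities.}
Jackson~\cite{Jac97} learned majorities of parities with queries by boosting the Goldreich--Levin algorithm, and Theorem~\ref{thm:majority} is derived from our weak learner in the same spirit.
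Gopalan, Klivans, and Meka~\cite{GKM12} learned functions of $k$ halfspaces with queries in time $(n/\eps)^{O(k)}$.
Diakonikolas, Kane, Ma, Ren, and Tran~\cite{DKMRT26} learn intersections of $k$ quadratic PTFs from noiseless Gaussian examples in time $n^{O(k)}2^{O_k(\log^3(1/\eps))}$.

\paragraph{Higher-Order Goldreich--Levin Algorithms.}
Over finite fields, algorithms that find a correlated polynomial were given in degree two by Tulsiani and Wolf~\cite{TW14} and by~\cite{ADGG26}, and in degree three by Kim, Li, and Tidor~\cite{KLT23}.
They rely on additive combinatorics and return an actual polynomial, which our weak learner does not.
In exchange, we handle every degree and arbitrary real coefficients, with polynomial dependence on the accuracy.

\paragraph{Sources of the Techniques.}
Processing the coordinates one at a time goes back to~\cite{GL89,KM93}.
Our starting point was the improper agnostic learner for matrix product states of Bakshi et al.~\cite{BBK24}, which builds on~\cite{CPF10} and keeps a low-dimensional subspace at each split.
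The rows of a quadratic phase can span a space of exponential dimension, so we replace linear reconstruction of rows by a call to a learner of lower degree.
Lowering the degree by taking ratios is Weyl differencing, and approximating a matrix from sampled rows is familiar from Frieze and Kannan~\cite{FK99}.

Building a function that imitates $f$ against a class of tests is the subject of~\cite{TTV09,HKRR18}, where the property is now called \emph{multiaccuracy}.
A multiaccurate function need not correlate with $f$~\cite{CGKR25}.
Step~3 addresses this with an update in the style of Frank and Wolfe~\cite{FW56}; a different reduction from agnostic learning to multiaccuracy appears in~\cite{CGK26}.
Our last step is a form of distribution-specific agnostic boosting~\cite{KK09,Fel10}, following the calibrated multiaccuracy argument of~\cite{GHKRW23}.

\section{Preliminaries}
\label{sec:preliminaries}

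We write $\D:=\{w\in\C:|w|\le1\}$ and $(t)_+:=\max\{t,0\}$, and we set $\sign(0):=1$.
The letter $C$ denotes a universal constant that may change from line to line, and $\poly(\cdot)$ in Sections~\ref{sec:preliminaries}--\ref{sec:product} denotes a universal polynomial, independent of $d$.
A parameter is \emph{dyadic} if it equals $2^{-j}$ for an integer $j\ge0$.

\paragraph{Product Spaces.}
Until Section~\ref{sec:product}, $\Sigma$ is an alphabet of size $m\ge2$ and $\mu$ is a product distribution on $\Sigma^n$.
Its marginals on the first $i$ and the last $n-i$ coordinates are $\mu_{\le i}$ and $\mu_{>i}$.
The set $\Sigma^0$ consists of the empty string.
Functions are defined at all points, including those of probability zero.

\paragraph{Inner Products.}
We write $\ip{a}{b}:=\E[a\overline b]$, $\|a\|^2:=\ip{a}{a}$, and $\|a\|_1:=\E|a|$, with respect to $\mu$ or the relevant marginal.
Expanding $\|b\|^2=\|a-(a-b)\|^2$ gives
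\begin{equation}
\label{eq:convexity}
  \|a\|^2-\|b\|^2\le2\re\ip{a-b}{a}\,.
\end{equation}

\subsection{Polynomial Phases}

A function $p:\Sigma^n\to\R$ has \emph{degree at most $d$} if it is a sum of functions that each depend on at most $d$ coordinates.
We then call $e^{\mathrm{i}p}$ a \emph{phase of degree $d$} and $\sign(p)$ a \emph{degree-$d$ PTF on $\Sigma^n$}.
Let $\calP_d$ be the set of phases of degree $d$, and define
\[
  \corr_d(f):=\sup_{\chi\in\calP_d}|\ip{f}{\chi}|\,,
  \qquad
  \|H\|_{(d)}:=\inf\Bigl\{\sum_j|c_j|:H=\sum_jc_j\chi_j,\ \chi_j\in\calP_d\Bigr\}\,,
\]
where the sums are finite.
We call $\|H\|_{(d)}$ the \emph{phase norm} of $H$.
It satisfies the triangle inequality, and it is submultiplicative because $\calP_d$ is closed under products.
Directly from the definitions,
\begin{equation}
\label{eq:duality}
  |\ip{f}{H}|\le\corr_d(f)\,\|H\|_{(d)}\,.
\end{equation}

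\begin{lemma}[Differencing]
\label{lem:differencing}
Let $d\ge1$, $\chi\in\calP_d$, and $x,q\in\Sigma^i$.
Then $y\mapsto\chi(x,y)\overline{\chi(q,y)}$ is a phase of degree $d-1$ on $\Sigma^{n-i}$.
\end{lemma}

\begin{proof}
Write $\chi=e^{\mathrm{i}p}$ and $p=\sum_{|S|\le d}p_S$, where $p_S$ depends only on the coordinates in $S$.
In $p(x,y)-p(q,y)$, the terms with $S\subseteq\{i+1,\ldots,n\}$ cancel.
Every other term involves at most $d-1$ coordinates of $y$.
\end{proof}

\subsection{Polynomial Threshold Functions}

We use the theorem of Muroga, Toda, and Takasu~\cite{MTT61}: every halfspace on $\{0,1\}^N$ has a representation whose weights and threshold are integers of magnitude $2^{O(N\log N)}$.
We combine it with the classical logarithmic bound on the Fourier $\ell_1$-norm of an interval.

\begin{lemma}[PTFs have small phase norm]
\label{lem:ptf-norm}
For $d,n\ge1$, every degree-$d$ PTF $h$ on $\Sigma^n$ satisfies $\|h\|_{(d)}\le(nm)^{Cd}$.
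\end{lemma}

\begin{proof}
The function $h$ is a halfspace in the $N\le(nm+1)^d$ indicators $\mathbf 1\{z_S=a\}$, where $|S|\le d$ and $a\in\Sigma^S$.
Hence $h=\sign(P)$, where $P$ is integer-valued, has degree at most $d$, and satisfies $|P|<U$ for an integer $U=2^{O(N\log N)}$.

Identify $\{-U,\ldots,U-1\}$ with $\Z_{2U}$, and expand $\sign(v)=\sum_{-U<j\le U}c_je^{\pi\mathrm{i}jv/U}$ on this set.
Summing a geometric series shows that $c_j=0$ for even $j$, and that for odd $j$,
\[
  |c_j|=\frac1{U\,|\sin(\pi j/2U)|}\le\frac1{|j|}\,.
\]
Each function $e^{\pi\mathrm{i}jP/U}$ lies in $\calP_d$.
Therefore $\|h\|_{(d)}\le2(1+\ln U)=O(N\log N)$.
\end{proof}

\subsection{Nonadaptive Learners}

\begin{definition}[Nonadaptive learner]
\label{def:learner}
A \emph{nonadaptive learner} $\calA$ on $(\Sigma^n,\mu)$ consists of two procedures.
\begin{enumerate}
  \item A randomized \emph{setup}, which may draw samples from $\mu$ but has no access to the target. It outputs a seed $\omega$ and a query set $R_\omega\subseteq\Sigma^n$.
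  \item A deterministic \emph{evaluator}. Given $\omega$, the table of values on $R_\omega$ of any function $f:\Sigma^n\to\D$, and a point $z\in\Sigma^n$, it outputs a value $(\calA_\omega f)(z)\in\D$.
\end{enumerate}
The learner has \emph{cost} $c$ if both procedures always take at most $c$ steps. In particular, $|R_\omega|\le c$.
\end{definition}

The seed and the table form a complete description of the hypothesis $\calA_\omega f$.
We count an arithmetic operation as one step, and discuss precision in Remark~\ref{rem:precision}.

\subsection{Gradient Descent}

For dyadic $\alpha$ and $w\in\C$, define $\clip_\alpha(w)$ by projecting $w$ onto $\D$ and then rounding the real and imaginary parts toward zero to multiples of $\alpha^2/2$.
The result lies in $\D$, is real if $w$ is real, and can be found by binary search.
Projection does not increase the distance to a point of $\D$, and rounding moves a point by at most $\alpha^2$.
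Hence
\begin{equation}
\label{eq:clip}
  |a-\clip_\alpha(w)|^2\le|a-w|^2+4\alpha^2\qquad(a\in\D)\,.
\end{equation}
The following is the standard regret bound for online gradient descent~\cite{Zin03}.

\begin{lemma}
\label{lem:regret}
Let $\alpha$ be dyadic and $T:=\alpha^{-2}$.
Let $V_0,\ldots,V_{T-1}:\Sigma^n\to\C$ satisfy $|V_t|\le2$ pointwise, and put $\phi_0:=0$ and $\phi_{t+1}:=\clip_\alpha(\phi_t+\alpha V_t)$.
Then every $G:\Sigma^n\to\D$ satisfies
\[
  \frac1T\sum_{t<T}\re\ip{G-\phi_t}{V_t}\le5\alpha\,.
\]
\end{lemma}

\begin{proof}
By~\eqref{eq:clip}, $\|G-\phi_{t+1}\|^2\le\|G-\phi_t\|^2-2\alpha\re\ip{G-\phi_t}{V_t}+8\alpha^2$.
Summing over $t$ and using $\|G\|\le1$ bounds the average by $9/(2\alpha T)\le5\alpha$.
\end{proof}

\section{A Weak Learner for Polynomial Phases}
\label{sec:weak}

This section proves our main technical result.

\begin{theorem}[Weak learner]
\label{thm:weak}
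For all $d,n\ge0$ and $\eta\in(0,1)$, there is a nonadaptive learner $\calA$ of cost at most $\bigl((n+2)m/\eta\bigr)^{C^{d+1}}$ such that, for every product distribution $\mu$ on $\Sigma^n$ and every $f:\Sigma^n\to\D$,
\begin{equation}
\label{eq:weak}
  \E_\omega\re\ip{f}{\calA_\omega f}\ge\corr_d(f)^2-\eta\,.
\end{equation}
\end{theorem}

We call a nonadaptive learner satisfying~\eqref{eq:weak} a \emph{$(d,\eta)$-weak learner}.
The proof is by induction on $d$.
In Sections~\ref{subsec:sweep}--\ref{subsec:evaluation}, we fix $d,n\ge1$ and a dyadic $\lambda\le1/16$, and set
\[
  \alpha:=\lambda^2\,,\qquad T:=\alpha^{-2}\,.
\]
We assume that for each $i\in[n]$ we have a $(d-1,\lambda^2)$-weak learner $\calB^{(i)}$ on $(\Sigma^{n-i},\mu_{>i})$ of cost at most $c$.

\subsection{The Sweep}
\label{subsec:sweep}

Figure~\ref{fig:sweep} defines a random map $F\mapsto\calS F$ on functions from $\Sigma^n$ to $\D$.
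It defines each intermediate function on the entire domain.
We show in Section~\ref{subsec:evaluation} that only a few of these values need to be computed.

\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{0.94\textwidth}
\medskip
\textbf{Input.} A function $F:\Sigma^n\to\D$.

\smallskip
\textbf{Seed.} For each $i\in[n]$ and $0\le t<T$, a prefix $q_{i,t}\sim\mu_{\le i}$ and a seed $\omega_{i,t}$ for $\calB^{(i)}$, all independent.

\smallskip
\textbf{Algorithm.} Set $g_0:=F$. For $i=1,\ldots,n$, perform the following \emph{stage}, writing points as $(x,y)\in\Sigma^i\times\Sigma^{n-i}$.
\begin{enumerate}
  \item Set $\phi_0:=0$.
  \item For $t=0,\ldots,T-1$, define
  \begin{align*}
    u_t(y)&:=\tfrac12\,(F-\phi_t)(q_{i,t},y)\,,\\
    r_{t,x}(y)&:=\tfrac12\,(g_{i-1}-\phi_t)(x,y)\,\overline{u_t(y)}\,,\\
    W_t(x,y)&:=u_t(y)\cdot\bigl(\calB^{(i)}_{\omega_{i,t}}r_{t,x}\bigr)(y)\,,\\
    \phi_{t+1}&:=\clip_\alpha\bigl(\phi_t+\alpha(W_t-\lambda\phi_t)\bigr)\,.
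  \end{align*}
  \item Set $g_i:=\frac1T\sum_{t<T}\phi_t$.
\end{enumerate}
\textbf{Output.} The function $\calS F:=g_n$.
\medskip
\end{minipage}}
\caption{The sweep. In each round, one seed $\omega_{i,t}$ is shared by all rows $x$.}
\label{fig:sweep}
\end{figure}

All of the functions $u_t$, $r_{t,x}$, $W_t$, $\phi_t$, and $g_i$ take values in $\D$.
In particular, $r_{t,x}$ is a valid input to $\calB^{(i)}$.

\subsection{The Sweep Preserves Correlations}
\label{subsec:analysis}

Fix $F:\Sigma^n\to\D$ and $\chi\in\calP_d$.
The phase $\chi$ is used only in the analysis.
For $0\le i\le n$ and $a:\Sigma^n\to\C$, define a function $M_ia$ on $\Sigma^{n-i}$ by
\[
  (M_ia)(y):=\E_{x\sim\mu_{\le i}}\bigl[a(x,y)\,\overline{\chi(x,y)}\bigr]\,.
\]
Thus $M_na$ is the scalar $\ip{a}{\chi}$.
Since $\mu$ is a product distribution, $(M_ia)(y)=\E_{b\sim\mu_i}(M_{i-1}a)(b,y)$, and Jensen's inequality gives
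\begin{equation}
\label{eq:monotone}
  \|M_ia\|\le\|M_{i-1}a\|\,.
\end{equation}

\begin{lemma}[One stage]
\label{lem:stage}
Let $i\in[n]$.
Conditional on any outcome of the first $i-1$ stages,
\begin{align}
  \E\|M_i(F-g_i)\|^2&\le\|M_{i-1}(F-g_{i-1})\|^2+6\sqrt\lambda\,,\label{eq:stage-error}\\
  \E\|g_i\|^2&\le\|g_{i-1}\|^2+14\lambda\,.\label{eq:stage-norm}
\end{align}
\end{lemma}

\begin{proof}
Write $G:=g_{i-1}$, which is fixed by the conditioning, and drop the index $i$ from $q_{i,t}$, $\omega_{i,t}$, and $\calB^{(i)}$.
Put
\[
  v_t:=\bigl|\ip{M_i(G-\phi_t)}{M_i(F-\phi_t)}\bigr|\,.
\]

We first show that $W_t$ correlates with $G-\phi_t$ when $v_t$ is large.
Condition on the rounds before $t$, which fixes $\phi_t$ and $v_t$.
By the definitions of $W_t$ and $r_{t,x}$,
\[
  \ip{G-\phi_t}{W_t}=2\E_x\ip{r_{t,x}}{\calB_{\omega_t}r_{t,x}}\,.
\]
The function $r_{t,x}$ depends on $q_t$ but not on $\omega_t$, so the guarantee of $\calB$ applies to it for each fixed $x$ and $q_t$.
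By Lemma~\ref{lem:differencing}, the function $\psi_{x,q}(y):=\chi(x,y)\overline{\chi(q,y)}$ is a phase of degree $d-1$.
Consequently,
\begin{align*}
  \E_{q_t,\omega_t}\re\ip{G-\phi_t}{W_t}
  &\ge2\E_{x,q_t}\bigl|\ip{r_{t,x}}{\psi_{x,q_t}}\bigr|^2-2\lambda^2\\
  &\ge2\Bigl|\E_{x,q_t}\ip{r_{t,x}}{\psi_{x,q_t}}\Bigr|^2-2\lambda^2\,.
\end{align*}
Since $x$, $q_t$, and $y$ are independent,
\begin{align*}
  \E_{x,q_t}\ip{r_{t,x}}{\psi_{x,q_t}}
  &=\frac14\E_{x,q_t,y}\Bigl[\bigl((G-\phi_t)\overline\chi\bigr)(x,y)\cdot\overline{\bigl((F-\phi_t)\overline\chi\bigr)(q_t,y)}\Bigr]\\
  &=\frac14\ip{M_i(G-\phi_t)}{M_i(F-\phi_t)}\,.
\end{align*}
We conclude that
\begin{equation}
\label{eq:progress}
  \E_{q_t,\omega_t}\re\ip{G-\phi_t}{W_t}\ge\frac{v_t^2}8-2\lambda^2\,.
\end{equation}

Next, \eqref{eq:convexity} gives $\re\ip{G-\phi_t}{-\lambda\phi_t}\ge\frac\lambda2(\|\phi_t\|^2-\|G\|^2)$.
Apply Lemma~\ref{lem:regret} with $V_t:=W_t-\lambda\phi_t$, take expectations over the whole stage, and use~\eqref{eq:progress}.
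This yields
\begin{equation}
\label{eq:master}
  \frac1T\sum_{t<T}\E\Bigl[\frac{v_t^2}8+\frac\lambda2\bigl(\|\phi_t\|^2-\|G\|^2\bigr)\Bigr]\le5\alpha+2\lambda^2=7\lambda^2\,.
\end{equation}
Dropping the term $v_t^2/8$ and using $\|g_i\|^2\le\frac1T\sum_{t<T}\|\phi_t\|^2$ proves~\eqref{eq:stage-norm}.

For~\eqref{eq:stage-error}, we instead use $\|\phi_t\|^2-\|G\|^2\ge-1$ in~\eqref{eq:master}.
Since $\lambda\le1/16$, we obtain $\frac1T\sum_t\E v_t^2\le56\lambda^2+4\lambda\le8\lambda$.
By Cauchy--Schwarz,
\[
  \frac1T\sum_{t<T}\E v_t\le3\sqrt\lambda\,.
\]
Now apply~\eqref{eq:convexity} with $a:=M_i(F-\phi_t)$ and $b:=M_i(F-G)$.
Here $a-b=M_i(G-\phi_t)$, so
\[
  \|M_i(F-\phi_t)\|^2\le\|M_i(F-G)\|^2+2v_t\le\|M_{i-1}(F-G)\|^2+2v_t\,,
\]
where the last step is~\eqref{eq:monotone}.
Averaging over $t$, taking expectations, and using convexity of the squared norm proves~\eqref{eq:stage-error}.
\end{proof}

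\begin{proposition}[Guarantees of the sweep]
\label{prop:sweep}
For every $F:\Sigma^n\to\D$ and every $\chi\in\calP_d$,
\[
  \E\bigl|\ip{F-\calS F}{\chi}\bigr|^2\le6n\sqrt\lambda\,,
  \qquad
  \E\|\calS F\|^2\le\|F\|^2+14n\lambda\,.
\]
\end{proposition}

\begin{proof}
Take expectations in Lemma~\ref{lem:stage} and sum over $i$.
We have $g_0=F$, so $M_0(F-g_0)=0$, and we have $M_n(F-g_n)=\ip{F-\calS F}{\chi}$.
\end{proof}

\subsection{Evaluating the Sweep}
\label{subsec:evaluation}

\begin{proposition}[One-pass evaluation]
\label{prop:evaluation}
The sweep $\calS$ is a nonadaptive learner of cost $\poly(n,m,T,c)$.
\end{proposition}

\begin{proof}
The setup draws the seed described in Figure~\ref{fig:sweep}.
Let $Q_i:=\{q_{i,t}:t<T\}\subseteq\Sigma^i$, and let $R_i\subseteq\Sigma^{n-i}$ be the union over $t<T$ of the query sets of $\calB^{(i)}_{\omega_{i,t}}$.
Then $|Q_i|\le T$ and $|R_i|\le Tc$.

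We first consider one stage.
Suppose $Q_i\subseteq X\subseteq\Sigma^i$ and $R_i\subseteq Y\subseteq\Sigma^{n-i}$.
We claim that
\begin{equation}
\label{eq:local}
  g_i|_{X\times Y}\quad\text{can be computed from}\quad g_{i-1}|_{X\times R_i}\quad\text{and}\quad F|_{Q_i\times Y}
\end{equation}
in time $\poly(n,T,c,|X|,|Y|)$.
Indeed, suppose that $\phi_t$ is known on $X\times Y$, as it is for $t=0$.
Since $q_{i,t}\in Q_i\subseteq X$, we can compute $u_t$ on $Y$.
Since $R_i\subseteq Y$, we can then compute $r_{t,x}$ on $R_i$ for each $x\in X$.
These values include the table needed by the evaluator of $\calB^{(i)}_{\omega_{i,t}}$.
Thus $|X||Y|$ calls to that evaluator give $W_t$, and hence $\phi_{t+1}$, on $X\times Y$.
This proves~\eqref{eq:local}.

Now let $z\in\Sigma^n$ be the point at which we want to evaluate $\calS F$.
Writing $z_{\le i}$ for the prefix of length $i$, define
\[
  X_i:=\{z_{\le i}\}\cup\{q_{\le i}:q\in Q_j,\ j\ge i\}\,,
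  \qquad
  Y_i:=
  \begin{cases}
    R_i\cup(\Sigma\times R_{i+1})&\text{if }i<n\,,\\
    \Sigma^0&\text{if }i=n\,.
  \end{cases}
\]
We have $Q_i\subseteq X_i$ and $R_i\subseteq Y_i$, with $|X_i|\le nT+1$ and $|Y_i|\le(m+1)Tc$.
For $i\ge2$, we also have $X_i\subseteq X_{i-1}\times\Sigma$.
Therefore, as subsets of $\Sigma^n$,
\[
  X_i\times R_i\ \subseteq\ X_{i-1}\times\Sigma\times R_i\ \subseteq\ X_{i-1}\times Y_{i-1}\,.
\]
By~\eqref{eq:local}, the table of $g_i$ on $X_i\times Y_i$ can be computed from the table of $g_{i-1}$ on $X_{i-1}\times Y_{i-1}$ and the values of $F$ on $Q_i\times Y_i$.
For $i=1$, the required values of $g_0=F$ lie in $\Sigma\times R_1$.
We compute these $n$ tables in order, and the last one contains $g_n(z)$.

This computation reads $F$ only on the set
\[
  (\Sigma\times R_1)\ \cup\ \bigcup_{i=1}^n\,(Q_i\times Y_i)\,.
\]
This set is determined by the seed and does not depend on $z$, so the setup can output it as the query set.
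\end{proof}

\subsection{From Imitation to Correlation}

The next lemma uses the bound on $\|\calS F\|$ to produce a function that correlates with the target.

\begin{lemma}
\label{lem:correlation}
Let $\beta$ be dyadic.
Suppose that $\calS$ is a nonadaptive learner of cost $c'$ such that, for all $F:\Sigma^n\to\D$ and $\chi\in\calP_d$,
\begin{equation}
\label{eq:imitation}
  \E\bigl|\ip{F-\calS F}{\chi}\bigr|\le\beta^2\,,
  \qquad
  \E\|\calS F\|^2\le\|F\|^2+\beta^2\,.
\end{equation}
Then there is a $(d,5\beta)$-weak learner of cost $\poly(n,c',1/\beta)$.
\end{lemma}

\begin{proof}
Let $K:=\beta^{-2}$, and let $\calS_0,\ldots,\calS_K$ be copies of $\calS$ with independent seeds.
Given $f:\Sigma^n\to\D$, define
\[
  F_0:=f\,,\qquad a_j:=\calS_jF_j\,,\qquad F_{j+1}:=(1-\beta)a_j+\beta f\,.
\]
All these functions take values in $\D$, and $F_j$ is independent of the seed of $\calS_j$.
The output is $\calA f:=\frac1K\sum_{j<K}a_j$.

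The query set of $\calA$ is the union of the query sets of the $\calS_j$.
Once we have the table of $F_j$ on the query set of $\calS_j$, we can evaluate $a_j$ at any point in time $c'$.
At most $c'$ such evaluations, together with the table of $f$, give the table of $F_{j+1}$ on the query set of $\calS_{j+1}$.
Computing these tables in order gives the claimed cost.

Fix $\chi\in\calP_d$, and let $e_j:=\E|\ip{f-a_j}{\chi}|$.
Since $f-F_{j+1}=(1-\beta)(f-a_j)$, the first bound in~\eqref{eq:imitation} gives $e_0\le\beta^2$ and $e_{j+1}\le(1-\beta)e_j+\beta^2$.
Thus $e_j\le\beta$ for all $j$.
By Cauchy--Schwarz, and because $|\ip{a_j}{\chi}|$ and $|\ip{f}{\chi}|$ are at most one,
\begin{equation}
\label{eq:norm-lower}
  \E\|a_j\|^2\ge\E|\ip{a_j}{\chi}|^2\ge|\ip{f}{\chi}|^2-2\beta\,.
\end{equation}

Next, expand $\|F_{j+1}\|^2=\|a_j+\beta(f-a_j)\|^2$ and use $\|f-a_j\|\le2$.
The second bound in~\eqref{eq:imitation} gives
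\[
  \E\|a_{j+1}\|^2\le\E\|a_j\|^2+2\beta\,\E\bigl[\re\ip{f}{a_j}-\|a_j\|^2\bigr]+5\beta^2\,.
\]
Sum this over $j<K$.
Since $\|a_0\|^2\le1$, $\|a_K\|^2\ge0$, and $K\beta^2=1$, we obtain
\[
  \frac1K\sum_{j<K}\E\bigl[\re\ip{f}{a_j}-\|a_j\|^2\bigr]\ge-\frac{6}{2\beta K}=-3\beta\,.
\]
Together with~\eqref{eq:norm-lower}, this gives $\E\re\ip{f}{\calA f}\ge|\ip{f}{\chi}|^2-5\beta$.
The left side does not depend on $\chi$, so we may take the supremum over $\chi\in\calP_d$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:weak}}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
If $d=0$ or $n=0$, all phases are constant and $\corr_d(f)=|\E f|$.
The learner draws one point $q\sim\mu$ and outputs the constant function $f(q)$.
Then $\E_q\ip{f}{f(q)}=|\E f|^2$, as required.

Now let $d,n\ge1$, and assume the theorem in degree $d-1$ for all dimensions and accuracies.
Let $\beta$ and $\lambda$ be the largest dyadic numbers satisfying
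\[
  \beta\le\frac\eta5\,,\qquad\lambda\le\frac{\beta^8}{36n^2}\,.
\]
Construct the sweep from the $(d-1,\lambda^2)$-weak learners given by the induction hypothesis.
Samples from $\mu$ supply the samples from $\mu_{>i}$ that they need.
We have $6n\sqrt\lambda\le\beta^4$ and $14n\lambda\le\beta^2$, so Proposition~\ref{prop:sweep} and Cauchy--Schwarz give~\eqref{eq:imitation}.
Proposition~\ref{prop:evaluation} and Lemma~\ref{lem:correlation} then give a $(d,\eta)$-weak learner.

To bound its cost, put $N:=(n+2)m/\eta\ge4$, and suppose that the theorem holds in degree $d-1$ with exponent $b_{d-1}$.
Since $1/\lambda\le N^{C}$, each learner $\calB^{(i)}$ has cost at most $c=N^{Cb_{d-1}}$.
The new learner has cost $\poly(n,m,T,c,1/\beta)\le N^{C(b_{d-1}+1)}$.
Hence we may take $b_d=C(b_{d-1}+1)$, and $b_0=O(1)$.
This gives the stated bound.
\end{proof}

\section{Agnostic Learning over Finite Alphabets}
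\label{sec:finite}

We now boost the weak learner so that it competes with every function of small phase norm.
To treat single PTFs and majorities together, we allow competitors that take values outside $[-1,1]$.
For real-valued $f$ and $H$, define
\[
  \val_f(H):=\ip{f}{H}-\E\bigl[(|H|-1)_+\bigr]\,.
\]
If $f$ and $H$ are Boolean, then $\val_f(H)=\ip{f}{H}=1-2\,\err_f(H)$.

\subsection{Boosting the Weak Learner}

\begin{theorem}
\label{thm:boost}
For all $d,n,L\ge1$ and $\eps\in(0,1)$, there is a nonadaptive learner of cost $(nmL/\eps)^{2^{O(d)}}$ with the following guarantee.
For every product distribution on $\Sigma^n$ and every $f:\Sigma^n\to[-1,1]$, its output $s$ is Boolean and satisfies
\[
  \E\ip{f}{s}\ge\val_f(H)-\eps
  \qquad\text{for every }H:\Sigma^n\to\R\text{ with }\|H\|_{(d)}\le L\,.
\]
\end{theorem}

\begin{proof}
Let $\lambda$ be the largest dyadic number at most $\eps/(8L^2)$, and put $\alpha:=\lambda^2$ and $T:=\alpha^{-2}$.
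Let $\calA_0,\ldots,\calA_{T-1}$ be $(d,\lambda^2)$-weak learners from Theorem~\ref{thm:weak}, with independent seeds.
Starting from $\phi_0:=0$, define the real-valued functions
\[
  s_t:=\sign(\phi_t)\,,\qquad
  W_t:=\re\calA_t\Bigl(\frac{f-\phi_t}2\Bigr)\,,\qquad
  \phi_{t+1}:=\clip_\alpha\bigl(\phi_t+\alpha(W_t-\lambda s_t)\bigr)\,.
\]
The output is $s:=s_\tau$, where $\tau$ is uniform in $\{0,\ldots,T-1\}$ and is part of the seed.

Let $R$ be the union of the query sets of the $\calA_t$.
Given the table of $f$ on $R$ and a point $z$, we can compute $\phi_0,\phi_1,\ldots$ in order on $R\cup\{z\}$.
Thus this is a nonadaptive learner with the claimed cost.

Let $v_t:=\corr_d(f-\phi_t)$.
Conditional on the earlier seeds, the guarantee of $\calA_t$ gives
\[
  \E\ip{f-\phi_t}{W_t}\ge\frac{v_t^2}2-2\lambda^2\,.
\]
Since $|\phi_t|\le1$, we have $\phi_tH\le|\phi_t|+(|H|-1)_+$ pointwise.
Combining this with~\eqref{eq:duality},
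\[
  \ip{\phi_t}{s_t}=\|\phi_t\|_1\ge\ip{\phi_t}{H}-\E\bigl[(|H|-1)_+\bigr]\ge\val_f(H)-Lv_t\,.
\]
Now apply Lemma~\ref{lem:regret} with $G:=f$ and $V_t:=W_t-\lambda s_t$, and substitute these two bounds.
We obtain
\[
  \frac1T\sum_{t<T}\E\Bigl[\frac{v_t^2}2-\lambda Lv_t+\lambda\bigl(\val_f(H)-\ip{f}{s_t}\bigr)\Bigr]\le7\lambda^2\,.
\]
Finally, $v^2/2-\lambda Lv\ge-\lambda^2L^2/2$ for all real $v$.
Hence $\val_f(H)-\E\ip{f}{s}\le7\lambda+\lambda L^2/2\le\eps$.
\end{proof}

\begin{remark}[Precision]
\label{rem:precision}
The analysis already accounts for all rounding, which occurs only in $\clip_\alpha$.
All remaining arithmetic is exact, and divides only by powers of two.
Each $g_i$ with $i\ge1$ is an average of rounded values, so its precision depends neither on $i$ nor on that of $F$.
Passing from $F$ to $r_{t,x}$ at most doubles the number of bits, up to an additive $O(\log(1/\lambda))$, and this happens once per degree.
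Thus, if the values of $f$ have $b$ binary digits, all numbers in Theorem~\ref{thm:boost} have $2^{O(d)}(b+\log(nmL/\eps))$ digits.
Our time bounds therefore also hold for bit operations.
\end{remark}

A guarantee in expectation can be converted into one that holds with good probability.

\begin{lemma}[Confidence]
\label{lem:confidence}
Let $f$ be Boolean, let $a\ge0$, and let $\eps\in(0,1/2)$.
Suppose that an algorithm making nonadaptive queries outputs a Boolean $s$ with $\E\ip{f}{s}\ge1-2a-\eps/2$.
Using $\lceil8/\eps\rceil$ runs and $O(\eps^{-2}\log(1/\eps))$ further nonadaptive queries, and without knowing $a$, one can find a hypothesis of error at most $a+\eps$ with probability at least $2/3$.
\end{lemma}

\begin{proof}
We may assume $a+\eps\le1$.
The assumption says that $\E\err_f(s)\le a+\eps/4$.
By Markov's inequality, a run has error greater than $a+\eps/2$ with probability at most $(a+\eps/4)/(a+\eps/2)\le1-\eps/4$.
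All runs do so with probability at most $e^{-2}<1/6$.
Query $f$ at fresh samples from $\mu$, and return the hypothesis with the smallest empirical error.
By Hoeffding's inequality, all empirical errors are accurate to within $\eps/4$ with probability at least $5/6$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:modular}}

\begin{proof}[Proof of Theorem~\ref{thm:modular}]
Let $h=\theta(P\bmod\ell)$ be an optimal function in $\mathcal C$.
Fourier expansion over $\Z_\ell$ gives $h=\sum_{j\in\Z_\ell}\widehat\theta(j)\,e^{2\pi\mathrm{i}jP/\ell}$.
By Cauchy--Schwarz and Parseval's identity, $\|h\|_{(d)}\le\sum_j|\widehat\theta(j)|\le\sqrt\ell$.
Apply Theorem~\ref{thm:boost} with $L=\sqrt\ell$ and accuracy $\eps/2$, and then Lemma~\ref{lem:confidence} with $a=\err_f(h)$.
\end{proof}

On the hypercube, Theorem~\ref{thm:main} follows in the same way, with $L$ given by Lemma~\ref{lem:ptf-norm}.
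The next section treats general distributions.

\section{Agnostic Learning under Arbitrary Product Distributions}
\label{sec:product}

We now let $\mu$ be an arbitrary product distribution on $\R^n$, possibly with atoms, and reduce to the case of a finite alphabet.

\subsection{Discretizing the Coordinates}

\begin{proposition}
\label{prop:discretize}
Let $d,k,B,L\ge1$ and $\eps\in(0,1)$, and put $K:=\lceil32Bknd/\eps\rceil$ and $m:=2K+1$.
There is an algorithm that makes nonadaptive queries to $f:\R^n\to\bits$ and outputs a Boolean hypothesis $s$ with the following guarantee.
Let $\Psi:\bits^k\to[-B,B]$ satisfy
\[
  \|\Psi(h_1',\ldots,h_k')\|_{(d)}\le L\qquad\text{for all degree-$d$ PTFs }h_1',\ldots,h_k'\text{ on }[m]^n\,.
\]
Then, for all degree-$d$ PTFs $h_1,\ldots,h_k$ on $\R^n$, the function $H:=\Psi(h_1,\ldots,h_k)$ satisfies
\[
  \E\ip{f}{s}\ge\val_f(H)-\eps\,.
\]
The running time, and the time needed to evaluate $s$, are at most $(nmL/\eps)^{2^{O(d)}}$.
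\end{proposition}

\begin{proof}
Draw $K$ samples from $\mu$.
Their $i$th coordinates divide $\R$ into at most $m$ \emph{cells}, namely the sampled values themselves and the open intervals that remain.
Numbering the cells defines a coordinatewise map $\kappa:\R^n\to[m]^n$.
Given the cells, the law $\nu$ of $\kappa(z)$ for $z\sim\mu$ is a product distribution from which we can sample.

\medskip\noindent\emph{Discretizing the competitor.}
This step is used only in the analysis.
For each $i$ and each cell $b$ of positive $\mu_i$-measure, independently draw a representative $\rho_i(b)$ from $\mu_i$ conditioned on that cell.
Set $\rho_i(b):=0$ for all other $b\in[m]$, and let $\rho:[m]^n\to\R^n$ act coordinatewise.
Each $h_j\circ\rho$ is a degree-$d$ PTF on $[m]^n$, so $H':=H\circ\rho$ satisfies $\|H'\|_{(d)}\le L$.

Let $z\sim\mu$ and $z':=\rho(\kappa(z))$.
Change $z$ into $z'$ one coordinate at a time, and consider the effect on $h_j$ of the $i$th change.
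The other coordinates are independent of $z_i$, $z_i'$, and the cells of coordinate $i$.
Fixing them leaves the sign of a univariate polynomial of degree at most $d$, which we may assume is nonzero.
Almost surely, $z_i$ and $z_i'$ lie in the same cell.
If the sign changes, this cell is an open interval containing a root $\xi$.
In that case, none of the $K$ sampled values lies in the closed interval with endpoints $\xi$ and $z_i$.

For a fixed $\xi$, at most two of any $K+1$ real numbers have the property that none of the others lies in the closed interval between it and $\xi$.
The $K$ sampled values and $z_i$ are exchangeable, so $z_i$ has this property with probability at most $2/K$.
A union bound over the roots, the coordinates, and the $k$ PTFs gives $\Pr[H(z)\ne H(z')]\le2knd/K$.
Therefore
\begin{equation}
\label{eq:competitor-error}
  \E\|H-H'\circ\kappa\|_1\le\frac{4Bknd}K\le\frac\eps8\,.
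\end{equation}

\medskip\noindent\emph{Discretizing the target.}
Let $f^*(b):=\E[f(z)\mid\kappa(z)=b]$, with $f^*(b):=0$ if $\nu(b)=0$.
Let $M$ be the least power of two that is at least $(16B/\eps)^2$, and put $J:=\lceil16BnmM/\eps\rceil$.
Define a random function $F:[m]^n\to[-1,1]$ as follows, independently for each $b\in[m]^n$.
Draw $J$ fresh samples from $\mu$.
For each $i$, take the first $M$ of their $i$th coordinates that lie in the cell $b_i$.
If there are fewer than $M$ for some $i$, declare failure and set $F(b):=0$.
Otherwise, assemble these values in order into $M$ points of $\R^n$, and let $F(b)$ be the average of $f$ on these points.

Conditional on success, the $M$ points are independent draws from $\mu$ conditioned on $\kappa(z)=b$.
The conditional expectation of $|F(b)-f^*(b)|$ is then at most $M^{-1/2}$.
To bound the probability of failure for $b\sim\nu$, view $b$ as $\kappa(z)$ for one further sample $z$.
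Failure in coordinate $i$ means that the cell of $z_i$ contains at most $M$ of the $J+1$ values.
At most $mM$ of the values lie in such cells, so by exchangeability this has probability at most $mM/J$.
Hence, with the norm taken under $\nu$,
\begin{equation}
\label{eq:target-error}
  \E\|F-f^*\|_1\le M^{-1/2}+\frac{nmM}J\le\frac\eps{8B}\,.
\end{equation}

\medskip\noindent\emph{The algorithm.}
Run the learner of Theorem~\ref{thm:boost} on $F$ under $\nu$, with accuracy $\eps/2$.
Let $s'$ be its hypothesis, and output $s:=s'\circ\kappa$.
We generate $F(b)$ only for the points $b$ in the learner's query set.
All queries to $f$ are thus chosen before any answer is seen.
Since $B\le m$, the time bound follows.

The learner's seed is independent of $F$ and $H'$ given the cells, so $\E\ip{F}{s'}\ge\E\val_F(H')-\eps/2$.
Using $|s'|=1$, $|H'|\le B$, and $|f|=1$, we also have
\begin{align*}
  \ip{f}{s}&=\ip{f^*}{s'}\ge\ip{F}{s'}-\|F-f^*\|_1\,,\\
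  \val_F(H')&\ge\val_{f^*}(H')-B\,\|F-f^*\|_1\,,\\
  \val_{f^*}(H')&=\val_f(H'\circ\kappa)\ge\val_f(H)-2\,\|H-H'\circ\kappa\|_1\,.
\end{align*}
Take expectations and apply~\eqref{eq:competitor-error} and~\eqref{eq:target-error}.
The total loss is at most $\eps/2+(B+1)\eps/(8B)+\eps/4\le\eps$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:majority}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:discretize} with accuracy $\eps/2$, with $k=B=1$, and with $\Psi$ the identity.
Then $m=O(nd/\eps)$, and by Lemma~\ref{lem:ptf-norm} we may take $L=(nm)^{Cd}$.
For every degree-$d$ PTF $h$, the output satisfies $\E\ip{f}{s}\ge1-2\,\err_f(h)-\eps/2$.
The algorithm does not depend on $h$, so
\[
  \E\ip{f}{s}\ge1-2\,\OPT_{f,d}-\frac\eps2\,.
\]
Lemma~\ref{lem:confidence}, whose proof applies on any domain, now gives the error guarantee.
The running time is $(nd/\eps)^{2^{O(d)}}$.
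Since $n/\eps\ge2$, we have $d\le(n/\eps)^d$, so this is $(n/\eps)^{2^{O(d)}}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:majority}]
Let $\Psi(b):=1+2(b_1+\cdots+b_k)$ and $B:=2k+1$.
The function $H=\Psi(h_1,\ldots,h_k)$ satisfies $\sign(H)=h$ and $1\le|H|\le B$.
Therefore
\[
  \val_f(H)=1+\E\bigl[fH-|H|\bigr]=1-2\E\bigl[|H|\cdot\mathbf 1\{f\ne h\}\bigr]\ge1-2B\,\err_f(h)\,.
\]
By Lemma~\ref{lem:ptf-norm} and the triangle inequality, Proposition~\ref{prop:discretize} applies at accuracy $\eps/2$ with $m=O(k^2nd/\eps)$ and $L=B(nm)^{Cd}$.
Lemma~\ref{lem:confidence} with $a=B\,\err_f(h)$ gives the error guarantee, and the running time is $(nk/\eps)^{2^{O(d)}}$.
\end{proof}

\begin{remark}[Arbitrary functions of a few PTFs]
Let $\Psi:\bits^k\to\bits$ be arbitrary.
Expanding $\Psi$ as a multilinear polynomial and using submultiplicativity of the phase norm, we may take $B=1$ and $L=2^k(nm)^{Cdk}$ in Proposition~\ref{prop:discretize}.
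Hence the class of all Boolean functions of $k$ degree-$d$ PTFs is agnostically learnable to within $\eps$ of the optimal error, under every product distribution, in time $(nk/\eps)^{k\cdot2^{O(d)}}$.
\end{remark}

\begin{thebibliography}{GHKRW23}
\small

\bibitem[ADGG26]{ADGG26}
S.~Arunachalam, A.~Dutt, S.~Grewal, and A.~Gupte.
Marton's conjecture in polynomial time. arXiv:2609.20771, 2026.

\bibitem[BBK+24]{BBK24}
A.~Bakshi, J.~Bostanci, W.~Kretschmer, Z.~Landau, J.~Li, A.~Liu, R.~O'Donnell, and E.~Tang.
Learning the closest product state. arXiv:2411.04283, 2024.

\bibitem[BEHW89]{BEHW89}
A.~Blumer, A.~Ehrenfeucht, D.~Haussler, and M.~Warmuth.
Learnability and the Vapnik--Chervonenkis dimension. \emph{J.~ACM}, 1989.

\bibitem[CGKR25]{CGKR25}
S.~Casacuberta, P.~Gopalan, V.~Kanade, and O.~Reingold.
How global calibration strengthens multiaccuracy. arXiv:2504.15206, 2025.

\bibitem[CGK+26]{CGK26}
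S.~Casacuberta, P.~Gopalan, V.~Kanade, O.~Reingold, K.~Stavropoulos, and P.~Tankala.
Agnostic learning by imitating. arXiv:2611.05346, 2026.

\bibitem[CPF+10]{CPF10}
M.~Cramer, M.~Plenio, S.~Flammia, R.~Somma, D.~Gross, S.~Bartlett, O.~Landon-Cardinal, D.~Poulin, and Y.-K.~Liu.
Efficient quantum state tomography. \emph{Nature Communications}, 2010.

\bibitem[Dan16]{Dan16}
A.~Daniely. Complexity theoretic limitations on learning halfspaces. In \emph{STOC}, 2016.

\bibitem[DHK+10]{DHK10}
I.~Diakonikolas, P.~Harsha, A.~Klivans, R.~Meka, P.~Raghavendra, R.~Servedio, and L.-Y.~Tan.
Bounding the average sensitivity and noise sensitivity of polynomial threshold functions. In \emph{STOC}, 2010.

\bibitem[DKKTZ24]{DKKTZ24}
I.~Diakonikolas, D.~Kane, V.~Kontonis, C.~Tzamos, and N.~Zarifis.
Agnostically learning multi-index models with queries. In \emph{FOCS}, 2024.

\bibitem[DKMRT26]{DKMRT26}
I.~Diakonikolas, D.~Kane, M.~Ma, L.~Ren, and T.~Tran.
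Beyond multi-index models: Learning intersections of degree-2 PTFs. arXiv:2611.05114, 2026.

\bibitem[DKR23]{DKR23}
I.~Diakonikolas, D.~Kane, and L.~Ren.
Near-optimal cryptographic hardness of agnostically learning halfspaces and ReLU regression under Gaussian marginals. In \emph{ICML}, 2023.

\bibitem[DKS18]{DKS18}
I.~Diakonikolas, D.~Kane, and A.~Stewart.
Learning geometric concepts with nasty noise. In \emph{STOC}, 2018.

\bibitem[DMNN26]{DMNN26}
A.~De, E.~Mossel, S.~Nadimpalli, and J.~Neeman.
Efficient proper agnostic learning of halfspaces. arXiv preprint, November 2026.

\bibitem[Fel09]{Fel09}
V.~Feldman. On the power of membership queries in agnostic learning. \emph{JMLR}, 2009.

\bibitem[Fel10]{Fel10}
V.~Feldman. Distribution-specific agnostic boosting. In \emph{ICS}, 2010.

\bibitem[FK99]{FK99}
A.~Frieze and R.~Kannan. Quick approximation to matrices and applications. \emph{Combinatorica}, 1999.

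\bibitem[FW56]{FW56}
M.~Frank and P.~Wolfe. An algorithm for quadratic programming. \emph{Naval Research Logistics Quarterly}, 1956.

\bibitem[GHKRW23]{GHKRW23}
P.~Gopalan, L.~Hu, M.~Kim, O.~Reingold, and U.~Wieder.
Loss minimization through the lens of outcome indistinguishability. In \emph{ITCS}, 2023.

\bibitem[GKK08]{GKK08}
P.~Gopalan, A.~Kalai, and A.~Klivans.
A query algorithm for agnostically learning DNF? In \emph{COLT}, 2008.

\bibitem[GKM12]{GKM12}
P.~Gopalan, A.~Klivans, and R.~Meka.
Learning functions of halfspaces using prefix covers. In \emph{COLT}, 2012.

\bibitem[GL89]{GL89}
O.~Goldreich and L.~Levin. A hard-core predicate for all one-way functions. In \emph{STOC}, 1989.

\bibitem[HKRR18]{HKRR18}
\'U.~H\'ebert-Johnson, M.~Kim, O.~Reingold, and G.~Rothblum.
Multicalibration: Calibration for the (computationally-identifiable) masses. In \emph{ICML}, 2018.

\bibitem[Jac97]{Jac97}
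J.~Jackson. An efficient membership-query algorithm for learning DNF with respect to the uniform distribution. \emph{JCSS}, 1997.

\bibitem[Kan11]{Kan11}
D.~Kane. The Gaussian surface area and noise sensitivity of degree-$d$ polynomial threshold functions. \emph{Computational Complexity}, 2011.

\bibitem[Kan14]{Kan14}
D.~Kane. The correct exponent for the Gotsman--Linial conjecture. \emph{Computational Complexity}, 2014.

\bibitem[Kar23]{Kar23}
A.~Karchmer. Agnostic membership query learning with nontrivial savings: New results, techniques. arXiv:2311.06690, 2023.

\bibitem[KK09]{KK09}
A.~Kalai and V.~Kanade. Potential-based agnostic boosting. In \emph{NIPS}, 2009.

\bibitem[KKMS08]{KKMS08}
A.~Kalai, A.~Klivans, Y.~Mansour, and R.~Servedio.
Agnostically learning halfspaces. \emph{SIAM J.~Comput.}, 2008.

\bibitem[KLT23]{KLT23}
D.~Kim, A.~Li, and J.~Tidor. Cubic Goldreich--Levin. In \emph{SODA}, 2023.

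\bibitem[KM93]{KM93}
E.~Kushilevitz and Y.~Mansour. Learning decision trees using the Fourier spectrum. \emph{SIAM J.~Comput.}, 1993.

\bibitem[KSS94]{KSS94}
M.~Kearns, R.~Schapire, and L.~Sellie. Toward efficient agnostic learning. \emph{Machine Learning}, 1994.

\bibitem[MTT61]{MTT61}
S.~Muroga, I.~Toda, and S.~Takasu. Theory of majority decision elements. \emph{J.~Franklin Institute}, 1961.

\bibitem[Ope26]{Ope26}
OpenAI. Average sensitivity of polynomial threshold functions. Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem[PSW26]{PSW26}
L.~Pesenti, L.~Slot, and M.~Wiedmer.
Agnostic learning in (almost) optimal time via Gaussian surface area. arXiv:2603.06027, 2026.

\bibitem[TTV09]{TTV09}
L.~Trevisan, M.~Tulsiani, and S.~Vadhan.
Regularity, boosting, and efficiently simulating every high-entropy distribution. In \emph{CCC}, 2009.

\bibitem[TW14]{TW14}
M.~Tulsiani and J.~Wolf. Quadratic Goldreich--Levin theorems. \emph{SIAM J.~Comput.}, 2014.

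\bibitem[Zin03]{Zin03}
M.~Zinkevich. Online convex programming and generalized infinitesimal gradient ascent. In \emph{ICML}, 2003.

\end{thebibliography}

\end{document}
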